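\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\bF}{\mathbf{F}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\GL}{\mathbf{GL}}
\newcommand{\sconn}{\mathrm{sc}}
\let\ol\overline
\let\wt\widetilde
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\labelenumi}{\textup{(\alph{enumi})}}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
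\newtheorem{remark}[equation]{Remark}

\title{The local--global principle for isogenies of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a number field. We prove that the local--global principle for isogenies of prime degree $\ell$ holds, for every abelian variety over $K$ and all but finitely many $\ell$, if and only if $K$ has a real place. Over such a field, the primes at which there is a counterexample with irreducible $\ell$-torsion are bounded in terms of the dimension and the places of non-semistable reduction. The main ingredient is a statement about mod $\ell$ Galois representations of bounded ramification and weights: if $K$ has a real place and every element of the image has an eigenvalue in $\bF_\ell$, then some constituent has integral mean weight.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

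This paper determines the number fields over which isogenies of large prime degree obey a local--global principle:

\begin{theorem}[Informal version]
Over a number field with a real place, an abelian variety can violate the local--global principle for $\ell$-isogenies at only finitely many primes $\ell$. Over any other number field, some abelian variety violates it at infinitely many.
\end{theorem}

We first give a precise and more uniform statement and compare it with what was known. We then describe the result on Galois representations from which it follows.

\subsection{The main theorem}

Let $K$ be a number field with absolute Galois group $\Gamma_K$, and let $A/K$ be an abelian variety of dimension $g \ge 1$. An \emph{$\ell$-isogeny} is an isogeny of prime degree $\ell$. We say that $A$ has an $\ell$-isogeny \emph{locally} if its reduction at $v$ admits one over the residue field for a density~1 set of places $v$. By the Chebotarev theorem, this means that every element of $\Gamma_K$ has an eigenvalue in $\bF_\ell$ on $A[\ell]$. The pair $(A,\ell)$ is a \emph{counterexample} if $A$ has an $\ell$-isogeny locally but has none over $K$. Following Lombardo and Verzobio \cite{lv}, we call it a \emph{strong counterexample} if moreover $A[\ell]$ is irreducible.

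\begin{theorem} \label{thm:main}
For a number field $K$, the following are equivalent.
\begin{enumerate}
\item $K$ has a real place.
\item For every $A/K$, the pair $(A,\ell)$ is a counterexample for only finitely many $\ell$.
\item For every $A/K$, the pair $(A,\ell)$ is a strong counterexample for only finitely many $\ell$.
\item For every $g$ and every finite set $S$ of finite places, there is a constant $C(K,S,g)$ such that no $A/K$ of dimension $g$ that is semistable outside $S$ gives a strong counterexample with $\ell > C(K,S,g)$.
\end{enumerate}
\end{theorem}

In (d), nothing is assumed about the height of $A$, its endomorphisms, or its places of semistable bad reduction. For instance:

\begin{corollary} \label{cor:Q}
Let $A/\bQ$ be semistable of dimension $g$, and let $\ell$ be larger than a constant depending only on $g$. If $A$ has an $\ell$-isogeny locally, then $A[\ell]$ is reducible.
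\end{corollary}

The local--global problem for isogenies was introduced by Sutherland \cite{sutherland}, as an analogue of the problem for torsion points studied by Katz \cite{katz}. For elliptic curves it is well understood \cite{sutherland,anni,bc,vogt}; in particular, the primes at which counterexamples occur are bounded in terms of $K$. Abelian surfaces were considered by Cullinan \cite{cullinan}, by Banwait \cite{banwait}, and by Lombardo and Verzobio \cite{lv}, who ask how far this boundedness extends. The last paper is the closest to ours. It bounds $\ell$ in terms of $K$ for strong counterexamples with $g=2$ and $\End_K(A) \ne \bZ$. It proves the case $g=2$ of Corollary~\ref{cor:Q} for all $\ell \ne 5$, and likewise over fields with no unramified extension. It also constructs, for each $\ell>5$ with $\ell \equiv 5 \pmod 8$, a surface over $\bQ$ (depending on $\ell$) that gives a strong counterexample. Thus the constant in (d) must depend on $S$. The bounds in \cite{lv} come from a classification of subgroups of $\mathbf{GSp}_4(\bF_\ell)$. We know of no earlier finiteness theorem for arbitrary abelian varieties of dimension $g \ge 3$.

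In \S\ref{ss:further} we look more closely at the failure over totally imaginary fields. It cannot occur if all endomorphisms of $A$ are defined over $K$, or if $A_{\ol K}$ has no factor of CM type. The least dimension in which (c) fails is $3$.

\subsection{Eigenvalues of residual representations}

Put $k=\ol{\bF}_\ell$ and let $\omega$ be the mod $\ell$ cyclotomic character. Suppose that $\ell$ is unramified in $K$, and let $I \subset \Gamma_K$ be an inertia group above $\ell$. For $N \ge 1$ there is a surjective fundamental character $\theta_N \colon I \to \bF_{\ell^N}^\times$, whose norm to $\bF_\ell^\times$ is $\omega$. Every continuous character $I \to k^\times$ has the form
\[
\theta_N^{a_0+a_1\ell+\cdots+a_{N-1}\ell^{N-1}}
\]
for some $N$, with digits $0 \le a_i \le \ell-1$ not all equal to $\ell-1$. Replacing $N$ by a multiple only repeats the digits. The \emph{tame weights} of a representation are the digits of the characters of $I$ occurring in it.

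We say that a continuous representation $\rho \colon \Gamma_K \to \GL_n(\bF_\ell)$ has \emph{type $(S,b,e)$} if the following hold:
\begin{itemize}
\item At finite places $v \notin S$ with $v \nmid \ell$, inertia acts unipotently.
\item At places $v \in S$ with $v \nmid \ell$, the $e$th power of each element of inertia acts unipotently.
\item At all places above $\ell$, the tame weights lie in $[0,b]$.
\end{itemize}

\begin{theorem} \label{thm:key}
Suppose that $K$ has a real place and that $\ell$ is large in terms of $K,S,n,b,e$. Let $\rho \colon \Gamma_K \to \GL_n(\bF_\ell)$ have type $(S,b,e)$, and suppose that every element of its image has an eigenvalue in $\bF_\ell$. Then there are an irreducible constituent $W$ of $\rho \otimes k$ and an integer $0 \le \mu \le b$ such that
\[
\det W = \omega^{\mu \dim W}
\]
on every inertia group above $\ell$.
\end{theorem}

Informally, $W$ has even motivic weight $2\mu$, whereas abelian varieties have weight $1$. The theorem applies equally to any cohomology group of odd degree:

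\begin{corollary} \label{cor:odd}
Suppose that $K$ has a real place. Let $X/K$ be smooth and projective, and let $i$ be odd. For all but finitely many $\ell$, there is a positive density set of places at which the characteristic polynomial of Frobenius on $\mathrm{H}^i(X_{\ol K},\bQ_\ell)$ has no root modulo $\ell$.
\end{corollary}

Here is the idea of the proof of Theorem~\ref{thm:key}. The image of $\rho$ is approximated by a reductive group $HZ$, where $H$ is semi-simple and $Z$ is a torus. We consider a single coset $\sigma H$, where $\sigma$ is the product of a complex conjugation and an element $\tau$ of inertia at $\ell$ with $\omega(\tau)$ a non-square. On a suitably twisted torus in this coset, an eigenvalue that varies is rarely in $\bF_\ell$. So some $a \in \bF_\ell$ must be an eigenvalue of the entire coset. Such an eigenvalue can be computed from $Z$ alone, and so from the determinants of the summands of $\rho$ over a bounded extension. These determinants have only finitely many possible infinity types, which for large $\ell$ forces on them the symmetry of Hecke characters under complex conjugation. The outcome is a formula $a^2=\omega(\tau)^w$, where $w$ is the weight of a constituent. Hence $w$ is even.

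\begin{remark}
The group $H$ is due to Nori \cite{nori}. Enlarging it by algebraic tori attached to tame inertia is an idea of Serre \cite{serre:letter}, developed in \cite{wintenberger,hui}. Controlling a central torus through the determinants of the summands, which range over a finite list, is a technique used for $\ell$-adic representations by Patrikis, Snowden, and Wiles \cite[\S 2]{psw}; see \cite{serre:72,larsonvaintrob} for related arguments modulo $\ell$. We never need to identify $H$, which is why no big image conjecture is required.
\end{remark}

\section{Subgroups of \texorpdfstring{$\GL_n(\bF_\ell)$}{GLn(Fl)}} \label{s:groups}

In this section, ``bounded'' and ``large'' are in terms of $n$ and $b$ only, and $\ell$ is large. We put $V=k^n$.

\subsection{Characters of tori}

Let $T/\bF_\ell$ be a torus with character group $X$. The arithmetic Frobenius acts on $X$ by an automorphism $\phi$ of finite order, and $(\phi\chi)(t)=\chi(t)^\ell$ for $t \in T(\bF_\ell)$. The characters trivial on $T(\bF_\ell)$ are those in $(\ell-\phi)X$.

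\begin{lemma} \label{lem:torus}
Let $\Vert\cdot\Vert$ be a $\phi$-invariant norm on $X \otimes \bR$ that is at least $1$ on $X \setminus \{0\}$. The restriction of a non-zero $\chi \in X$ to $T(\bF_\ell)$ has order at least $(\ell-1)/\Vert\chi\Vert$.
\end{lemma}

\begin{proof}
If the order is $m$, then $m\chi=(\ell-\phi)\eta$ with $\eta \ne 0$, and so $m\Vert\chi\Vert \ge (\ell-1)\Vert\eta\Vert \ge \ell-1$.
\end{proof}

For a maximal torus of a semi-simple group, we use the norm $\Vert\lambda\Vert=\max_\alpha \vert\langle\lambda,\alpha^\vee\rangle\vert$, taken over the roots. The other torus we need is
\[
R=\Res_{\bF_{\ell^N}/\bF_\ell}\bG_m, \qquad N=n!.
\]
Its character group is $\bZ^N$, where $(a_i)$ acts on $R(\bF_\ell)=\bF_{\ell^N}^\times$ by $x \mapsto x^{\sum a_i\ell^i}$, and we use the sup norm. We write $\nu=(1,\ldots,1)$ for the norm character.

\subsection{Eigenvalues on a coset}

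For a connected semi-simple group $H/\bF_\ell$, let $H^{\sconn}$ be its simply connected cover and let $H(\bF_\ell)^+$ be the image of $H^{\sconn}(\bF_\ell)$. This is also the subgroup of $H(\bF_\ell)$ generated by unipotent elements \cite[12.4]{steinberg}.

\begin{proposition} \label{prop:coset}
Let $H \subset \GL_n$ be a connected semi-simple group over $\bF_\ell$ whose weights on $V$ have norm at most $n$. Let $\sigma \in \GL_n(\bF_\ell)$ normalize $H$. If every element of $\sigma H(\bF_\ell)^+$ has an eigenvalue in $\bF_\ell$, then some $a \in \bF_\ell^\times$ is an eigenvalue of every element of $\sigma H(k)$.
\end{proposition}

\begin{proof}
We work in $H^{\sconn}$, with Frobenius endomorphism $F$. Conjugation by $\sigma$ lifts to an automorphism $\theta$ of $H^{\sconn}$ commuting with $F$. We are free to multiply $\sigma$ by elements of $H(\bF_\ell)^+$. Given a Borel subgroup $B$ and a maximal torus $T \subset B$, the elements $s \in H^{\sconn}(k)$ such that $\sigma s$ normalizes $(B,T)$ form a coset $Y(B,T)$ of $T$. If $T$ and this coset are $F$-stable, then the coset has an $\bF_\ell$-point by Lang's theorem. In particular, we may assume that $\theta$ preserves an $F$-stable pair $(B,T)$. Then $\theta$ and $\phi$ induce commuting permutations of the simple roots in $X=X^*(T)$.

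We first find a $\theta$-invariant element $w$ of the Weyl group such that $w\phi$ has no non-zero fixed vector in $X^\theta$. (It is a twisted Coxeter element in the sense of Springer \cite[\S 7]{springer}.) For a $\theta$-orbit $O$ of simple roots, let $w_O$ be the longest element of the Weyl group of $O$, and let $\beta_O$ be the sum of the positive roots in the span of $O$. Both are $\theta$-invariant. For $\lambda \in X^\theta$, the number $\lambda_O=\langle\lambda,\alpha^\vee\rangle$ is independent of $\alpha \in O$, and
\[
w_O\lambda=\lambda-\lambda_O\beta_O.
\]
Choose representatives $O_1,\ldots,O_s$ for the $\theta$-orbits modulo the action of $\phi$, and put $w=w_{O_1}\cdots w_{O_s}$. It is enough to show that $w\lambda=\phi^{-1}\lambda$, with $\lambda \in X^\theta$, implies $\lambda=0$. We have
\[
\lambda-\phi^{-1}\lambda=\lambda-w\lambda=\sum_i c_i\beta_{O_i}, \qquad c_i=(w_{O_{i+1}}\cdots w_{O_s}\lambda)_{O_i}.
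\]
Average over the powers of $\phi$. The left side becomes $0$, while the averages of the $\beta_{O_i}$ are linearly independent. Hence all $c_i$ vanish, and descending induction gives $\lambda_{O_i}=0$ for all $i$. We also get $\phi\lambda=\lambda$, so $\lambda$ is orthogonal to every simple coroot, and is zero.

Now choose $x \in H^{\sconn}(k)$ such that $x^{-1}F(x)$ represents $w$, and put $(B',T')=x(B,T)x^{-1}$. Then $F(T')=T'$ and $F(B')=x(wBw^{-1})x^{-1}$. Since $w$ is $\theta$-invariant, $Y(wBw^{-1},T)=T=Y(B,T)$. Conjugating by $x$, we find that $Y(B',T')=Y(F(B'),T')$, so this coset is $F$-stable. Under the identification of $X^*(T')$ with $X$ given by $x$, its elements act through $\theta$ and Frobenius acts through $w\phi$. After changing $\sigma$ again and dropping the primes, we are therefore in the following situation: $\sigma$ normalizes $(B,T)$, the torus $T$ is defined over $\bF_\ell$, and no non-zero character of $T$ is fixed by both $\theta$ and $\phi$.

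The element $\sigma$ permutes the weight spaces $V_\lambda$, so $\sigma^N$ preserves each of them. Put $\wt\lambda=\sum_{i=0}^{N-1}\theta^i\lambda \in X^\theta$. For $t \in T(k)$, the element $(\sigma t)^N$ acts on $V_\lambda$ as $\wt\lambda(t)\sigma^N$. Write $V=V' \oplus V''$, where $V'$ is the sum of the $V_\lambda$ with $\wt\lambda=0$ and $V''$ is the sum of the others. Both are stable under $\sigma$ and $T$.

Suppose that $t \in T(\bF_\ell)$ and that $\sigma t$ has an eigenvalue in $\bF_\ell$ on $V''$. Then $y\wt\lambda(t) \in \bF_\ell^\times$ for some weight with $\wt\lambda \ne 0$ and some eigenvalue $y$ of $\sigma^N$. Thus $\xi(t)=y^{1-\ell}$, where $\xi=\phi\wt\lambda-\wt\lambda$. The character $\xi$ is non-zero and has norm at most $2nN$. By Lemma~\ref{lem:torus}, the proportion of such $t$ is at most $2n^3N/(\ell-1)<1$. The hypothesis now shows that some $\sigma t$ has an eigenvalue $a \in \bF_\ell^\times$ on $V'$.

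On $V'$ we have $(\sigma t)^N=\sigma^N$ for all $t \in T(k)$. The characteristic polynomial of $\sigma t$ on $V'$ therefore takes finitely many values, and is constant because $T$ is connected. So $a$ is an eigenvalue of every element of $\sigma T$. The unipotent radical of $B$ acts trivially on the composition factors of $V$ under the group generated by $\sigma$ and $B$, so the same is true of $\sigma B$. Finally, every element of $\sigma H(k)$ normalizes a Borel subgroup \cite[7.2]{steinberg}, and is therefore conjugate to an element of $\sigma B$.
\end{proof}

\subsection{An algebraic envelope}

The next result is a form of the construction of Nori and Serre. We give the proof since we need it uniformly in $G$.

\begin{proposition} \label{prop:envelope}
Let $G \subset \GL_n(\bF_\ell)$ act semi-simply on $V$. There are a connected semi-simple group $H \subset \GL_n$ over $\bF_\ell$, normalized by $G$, and a decomposition $V=\bigoplus_i V_i$ into $H$-stable subspaces permuted by $G$, with the following properties. Here $Z$ is the torus of automorphisms acting by a scalar on each $V_i$.
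\begin{enumerate}
\item The unipotent elements of $G$ generate $H(\bF_\ell)^+$, and the weights of $H$ on $V$ have norm at most $n$.
\item $G \cap HZ$ is a normal subgroup of $G$ of bounded index, and every $G$-stable subspace of $V$ is $HZ$-stable.
\item If $j \colon R_k \to \GL(V)$ has weights in $[0,b]^N$ and $j(R(\bF_\ell)) \subset G$, then $j(R_k) \subset HZ$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $G^+$ be generated by the unipotent elements $u \in G$, and let $H$ be generated by the one-parameter groups $t \mapsto \exp(t\log u)$. The groups $G^+$ and $H$ have the same invariant subspaces. By Clifford's theorem $H$ acts semi-simply, so it is reductive, and hence semi-simple. We use two results of Nori \cite[Theorems A and B]{nori}, valid for large $\ell$: we have $G^+=H(\bF_\ell)^+$, and $H_k$ is the group generated by the $\exp(tX)$ for all nilpotent $X \in \Lie(H_k)$.

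In particular, the root subgroups of $H$ are the groups $t \mapsto \exp(tX_\alpha)$, and these maps have degree less than $n$. If $v$ is a highest weight vector of weight $\lambda$ and $\alpha$ is a positive root, then $\exp(tX_{-\alpha})v$ has degree $\langle\lambda,\alpha^\vee\rangle$. So $\Vert\lambda\Vert<n$. The other weights lie in the convex hulls of the Weyl orbits of highest weights, and (a) follows.

Let $C$ be the centralizer of $H$ in $\GL(V)$. The group $G_1=G \cap HC$ has bounded index in $G$, as $H$ has boundedly many outer automorphisms. The group $D=C \cap HG_1$ is an extension of $G_1/(G_1 \cap H)$ by the center of $H(k)$, so it is finite of order prime to $\ell$. By Jordan's theorem, it has an abelian normal subgroup of bounded index $m$. This subgroup is diagonalizable, and so is generated by $n$ elements. The subgroup $J$ generated by the $m$th powers in $D$ is therefore abelian, of bounded index in $D$, and normalized by $G$. Thus $G_0=G \cap HJ$ has bounded index in $G$.

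Let the $V_i$ be the isotypic components of $V$ under $HJ$. They are permuted by $G$, and $J \subset Z$, so $G_0 \subset HZ$. A $G$-stable subspace is stable under $H$ and under $J \subset HG$, and so it is the sum of its intersections with the $V_i$. This proves (b).

For (c), let $R_0$ be the subgroup of $R(\bF_\ell)$ mapping into $G_0$. It has bounded index. By Lemma~\ref{lem:torus}, distinct characters of $R$ of norm at most $b$ remain distinct on $R_0$. Hence any $R_0$-stable subspace of $\End(V)$ is $R$-stable. This applies to $\Lie(H_k)$, so $j(R_k)$ normalizes $H$. Being connected, it lies in $HC$. For the same reason, the projectors onto the weight spaces of $R$ in $V$ lie in the linear span of $j(R_0)$. So $j(R_k)$ lies in the algebra spanned by $HJ$. If $j(x)=sz$ with $s \in H$ and $z \in C$, then $z$ belongs to this algebra and commutes with $H$. On $V_i$ the algebra acts as a full matrix algebra spanned by $H$, so $z$ is a scalar there. Thus $z \in Z$.
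\end{proof}

\section{Fields with a real place}

\subsection{Inertia and determinants} \label{ss:inertia}

Let $\ell$ be large and unramified in $K$. Let $\rho \colon \Gamma_K \to \GL_n(\bF_\ell)$ be semi-simple with tame weights in $[0,b]$, and apply Proposition~\ref{prop:envelope} to its image $G$. If $I$ is an inertia group above $\ell$, then $\rho(I)$ is the semi-direct product of a normal $\ell$-group and a cyclic group of order dividing $\ell^N-1$. The projection of $I$ to the cyclic group factors through $\theta_N$, and gives a homomorphism $j_I \colon R(\bF_\ell) \to G$. Using the digits of its characters, we extend it to a homomorphism $j_I \colon R_k \to \GL(V)$ with weights in $[0,b]^N$. By Proposition~\ref{prop:envelope},
\begin{equation} \label{eq:inertia}
j_I(R_k) \subset HZ, \qquad \rho(\tau) \in H(\bF_\ell)^+ \cdot j_I(\theta_N(\tau)) \quad \text{for } \tau \in I.
\end{equation}

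For a character $\delta$ of a normal subgroup of $\Gamma_K$ and $\gamma \in \Gamma_K$, write $\delta^\gamma(x)=\delta(\gamma x\gamma^{-1})$.

\begin{lemma} \label{lem:hecke}
Let $L/K$ be a finite Galois extension, let $c \in \Gamma_K$ be a complex conjugation, and let $\ell$ be large in terms of $L$ and two positive integers $B,e$. Let $\delta \colon \Gamma_L \to k^\times$ have tame weights in $[0,B]$, and suppose that $\delta^e$ is unramified at the finite places not above $\ell$. Then there is an integer $m(\delta) \in [0,2B]$ such that $\delta\delta^c=\omega^{m(\delta)}$ on every inertia group above $\ell$. Moreover $m(\delta^\gamma)=m(\delta)$ for all $\gamma \in \Gamma_K$.
\end{lemma}

\begin{proof}
Fix a place $\mathfrak l$ of $\ol\bQ$ above $\ell$ and identify its residue field with $k$. We may assume that $\ell$ is unramified in $L$. By local class field theory \cite[\S 1.5]{serre:72}, the restrictions of $\delta$ to the inertia groups above $\ell$ correspond to the character
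\[
(\cO_L/\ell)^\times \to k^\times, \qquad x \mapsto \prod_{s \colon L \to \ol\bQ} s(x)^{-n_s} \bmod \mathfrak l,
\]
where the $n_s \in [0,B]$ are the tame weights. For $\omega$, all exponents $n_s$ equal $1$. Global reciprocity, applied to $\delta^{2e}$, gives
\[
\prod_s s(\varepsilon)^{2en_s} \equiv 1 \pmod{\mathfrak l} \qquad \text{for } \varepsilon \in \cO_L^\times.
\]
There are finitely many possible tuples $(n_s)$, and $\cO_L^\times$ is finitely generated. So for large $\ell$ these congruences are equalities. By Dirichlet's unit theorem, $n_s+n_{\iota s}$ is then independent of $s$, for any complex conjugation $\iota$ of $\ol\bQ$. Its value $m(\delta)$ is twice the mean of the $n_s$. It is therefore independent of $\iota$, and unchanged on conjugating $\delta$.

The exponents of $\delta^c$ are the $n_{sc}$. If we extend $s$ to an automorphism of $\ol\bQ$, then $sc=(scs^{-1})s$, and $scs^{-1}$ is a complex conjugation. Hence $n_s+n_{sc}=m(\delta)$ for all $s$.
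\end{proof}

\subsection{Proof of Theorem~\ref{thm:key}}

Here ``bounded'' is in terms of $K,S,n,b,e$. We may assume that $\rho$ is semi-simple, and we use the notation above. Let $L/K$ be the Galois extension with group $G/(G \cap HZ)$. Its degree is bounded. It is unramified above $\ell$ by \eqref{eq:inertia}, and at the other finite places outside $S$ by Proposition~\ref{prop:envelope}(a). By the Hermite--Minkowski theorem, $L$ belongs to a finite set independent of $\rho$ and $\ell$. We may therefore apply Lemma~\ref{lem:hecke} to it, with $B=nb$.

Fix a complex conjugation $c \in \Gamma_K$, and define $\ol\imath$ by $\rho(c)V_i=V_{\ol\imath}$. Fix an inertia group $I$ above $\ell$, and choose $x \in R(\bF_\ell)$ with $\nu(x)$ a non-square in $\bF_\ell^\times$. Put
\[
\sigma=\rho(c)j_I(x) \in G.
\]
By Proposition~\ref{prop:coset}, some $a \in \bF_\ell^\times$ is an eigenvalue of every element of $\sigma H(k)$.

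Decompose $V$ into irreducible $G$-modules $W$. Each is the direct sum of the $HZ$-stable spaces $W_i=W \cap V_i$. The function $s \mapsto \det(\sigma s-a)$ on $H$ is the product of the corresponding functions for the spaces $W_i+W_{\ol\imath}$. Since $H$ is an irreducible variety, one of the factors vanishes identically. Fix $W$ and $i$ such that $a$ is an eigenvalue of every element of $\sigma H(k)$ on $U=W_i+W_{\ol\imath}$, and put $d=\dim W_i$.

Let $\psi$ be the character $z \mapsto z_iz_{\ol\imath}$ of $Z$. As $c^2=1$, the square of $\rho(c)z$ acts on $U$ by the scalar $\psi(z)$. The set $Z \cap j_I(x)H$ is non-empty by \eqref{eq:inertia}, and it is a coset of $Z \cap H$. For $z$ in this set, $\rho(c)z$ lies in $\sigma H(k)$, so $\psi(z)=a^2$. Thus $\psi$ is trivial on $Z \cap H$, which is \'etale since it is central in $H$ and $\ell$ is large. It follows that $\psi$ extends to a character of $HZ$ that is trivial on $H$, and that
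\begin{equation} \label{eq:square}
a^2=\psi(j_I(x)), \qquad \psi^d=\det\nolimits_{W_i}\cdot\det\nolimits_{W_{\ol\imath}}.
\end{equation}

The group $\Gamma_L$ acts on $\det W_i$ by a character $\delta$ satisfying the hypotheses of Lemma~\ref{lem:hecke}, and on $\det W_{\ol\imath}$ by $\delta^c$. Put $m=m(\delta)$. By \eqref{eq:inertia}, the characters $\psi^d \circ j_I$ and $\nu^m$ of $R$ agree on $R(\bF_\ell)$. They have bounded norm, so they are equal by Lemma~\ref{lem:torus}. Since $\nu$ is a primitive element of $\bZ^N$, the number $w=m/d$ is an integer, and $\psi \circ j_I=\nu^w$. Now \eqref{eq:square} reads $a^2=\nu(x)^w$. As $a \in \bF_\ell^\times$ and $\nu(x)$ is a non-square, $w$ is even. Write $w=2\mu$.

The non-zero spaces $W \cap V_{i'}$ are permuted transitively by $G$. They therefore all have dimension $d$, and their determinants have the same invariant $m$. Multiplying the relations of Lemma~\ref{lem:hecke} over them gives $(\det W)^2=\omega^{2\mu\dim W}$ on any inertia group $I'$ above $\ell$. By Lemma~\ref{lem:torus} again, $(\det_W \circ j_{I'})^2=\nu^{2\mu\dim W}$ as characters of $R$. So $\det_W \circ j_{I'}=\nu^{\mu\dim W}$. This gives the required identity, and shows that $0 \le \mu \le b$. \qed

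\subsection{Representations of odd weight}

Let $A/K$ have dimension $g$ and be semistable outside $S$. Suppose that $\ell$ is odd, unramified in $K$, and not below a place of $S$. Then $A[\ell]$ has type $(S,1,e)$ with $e=\#\GL_{2g}(\bZ/15\bZ)$. Indeed, $A$ is semistable over $K(A[15])$, and inertia acts unipotently at semistable places not above $\ell$. At a semistable place above $\ell$, the module $A[\ell]$ has a finite flat submodule with unramified quotient. For these facts see \cite[Expos\'e IX]{sga7}. The tame weights of a finite flat module are $0$ or $1$ by \cite[Corollaire 3.4.4]{raynaud}.

\begin{proposition} \label{prop:real}
Suppose that $K$ has a real place. Let $A/K$ have dimension $g$, be semistable outside $S$, and have an $\ell$-isogeny locally.
\begin{enumerate}
\item If $A[\ell]$ is irreducible, then $\ell$ is bounded in terms of $K,S,g$.
\item If $A$ has potentially good reduction at $v$, then $\ell$ is bounded in terms of $K,S,g,v$.
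\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that $\ell$ is large. Take $W$ and $\mu \in \{0,1\}$ from Theorem~\ref{thm:key}, and put $d=\dim W$.

In case (a), all constituents of $A[\ell] \otimes k$ are conjugate to $W$ under $\Gal(k/\bF_\ell)$. So $\omega^g=\det A[\ell]$ agrees with $\omega^{2g\mu}$ on inertia above $\ell$. This forces $\ell-1$ to divide $g$.

In case (b), the character $\eta=\omega^{-\mu d}\det W$ has $\eta^e$ unramified at all finite places. Thus $\eta^M=1$, where $M$ is $e$ times the narrow class number of $K$. Let $q$ be the norm of $v$. A Frobenius element at $v$ has characteristic polynomial in $\bZ[t]$ on the Tate module, with roots of absolute value $q^{1/2}$ \cite[Theorem 3]{serretate}. Hence there is a product $\pi$ of $d$ of these roots such that $\pi^M-q^{\mu dM}$ vanishes modulo a place above $\ell$. This algebraic integer is non-zero, because $\mu \ne 1/2$. Its degree and its conjugates are bounded, so its norm is bounded, and hence so is $\ell$.
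\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:odd}]
Let $\rho$ be the reduction of a stable lattice in the dual of $\mathrm{H}^i(X_{\ol K},\bQ_\ell)$, and let $S$ be the set of bad places of $X$. For large $\ell$, the tame weights of $\rho$ lie in $[0,i]$ by \cite{fl,fm}. By de Jong's theorem \cite[Proposition 6.3.2]{berthelot}, a subgroup of finite index in each inertia group at $S$, independent of $\ell$, acts unipotently. So $\rho$ has type $(S,i,e)$ with $e$ independent of $\ell$. Now repeat the proof of Proposition~\ref{prop:real}(b) at a good place. By Deligne's theorem, the Frobenius eigenvalues are algebraic integers independent of $\ell$ and of absolute value $q^{i/2}$, and $i/2$ is not an integer. So for large $\ell$ some element of the image has no eigenvalue in $\bF_\ell$. The Chebotarev theorem finishes the proof.
\end{proof}

\section{Totally imaginary fields}

The proof of Theorem~\ref{thm:key} used that complex conjugation is an involution. If $K$ is totally imaginary, we can arrange that every element acting as complex conjugation on a given CM field has order divisible by $4$ in a suitable finite quotient of $\Gamma_K$. This is the source of the examples below. Like the surfaces of \cite{lv}, they are built from twists of powers of CM elliptic curves, but here a single abelian variety works for infinitely many $\ell$.

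\subsection{A counterexample over every totally imaginary field}

\begin{proposition} \label{prop:imag}
If $K$ is totally imaginary, then there is an abelian variety $A/K$ such that $(A,\ell)$ is a strong counterexample for a positive density set of primes $\ell$.
\end{proposition}

\begin{proof}
We first choose some fields. Let $q>3$ be a prime that is unramified in the Galois closure of $K(\sqrt{-1})$ over $\bQ$, with Frobenius a complex conjugation. Then $q \equiv 3 \pmod 4$, and all places of $K$ above $q$ have local degree $2$. So $K$ splits the quaternion algebra $(-1,-q)$, which is ramified only at $q$ and $\infty$. In other words, $-q$ is a sum of two squares in $K$. Put $F=\bQ(\sqrt{-q})$. The quadratic extension $KF/K$ then lies in a cyclic quartic extension $K_4/K$.

The class number $h$ of $F$ is odd, by genus theory. Let $E$ be an elliptic curve with CM by $\cO_F$, defined over the field $\bQ(j)$ of degree $h$, where $j=j(E)$. The Hilbert class field $F(j)$ is Galois over $\bQ$ and unramified outside $q$ and $\infty$, so it meets $K$ in $\bQ$. Put
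\[
K_1=K(j), \qquad K_2=K_1F, \qquad K'=K_1K_4.
\]
Then $[K_1:K]=h$, the extensions $K_2/K$ and $K'/K$ are Galois, and $K'/K_1$ is cyclic of degree $4$ with quadratic subextension $K_2$.

Next we choose a quartic polynomial $f$ over $K'$ such that $\Gamma_{K'}$ acts on the roots of its $4h$ conjugates over $K$ through the full group $S_4^{4h}$. For each cycle type in $S_4$, take a different large place of $K$ that splits completely in $K'$. By the Chinese remainder theorem, we can make $f$ monic, separable with that factorization type at one place of $K'$ above it, and a product of distinct linear factors at all the others. The Frobenius elements at these places show that the intersection of the Galois group with each factor $S_4$ meets every conjugacy class of $S_4$. It is therefore the whole factor.

The action on the roots of the four conjugates of $f$ over $K_1$ gives a surjection $\Gamma_{K_1} \to S_4 \wr \bZ/4\bZ$. Let $S_4$ act on $\bZ^3$ as the rotation group of the cube, and let $\Gamma_{K_1}$ act on $M=(\bZ^3)^{\otimes 4}$ through the wreath product. Let $E \otimes M$ be the corresponding twist of $E^{81}$ over $K_1$, and put
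\[
A=\Res_{K_1/K}(E \otimes M), \qquad \text{so that} \qquad A[\ell]=\mathrm{Ind}_{\Gamma_{K_1}}^{\Gamma_K}(E[\ell] \otimes M).
\]
We take $\ell$ large, with $\ell \equiv 4 \pmod q$, and with $\ell \equiv -1$ modulo $4$ and modulo every odd prime $p \le h$ other than $q$. Then $\ell$ splits in $F$. Thus $\Gamma_{K_2}$ acts on $E[\ell]$ by two $\bF_\ell^\times$-valued characters $\chi$ and $\chi'$, and the other elements of $\Gamma_{K_1}$ exchange the two lines.

We claim that every $\tau \in \Gamma_{K_1}$ has an eigenvalue in $\bF_\ell$ on $E[\ell] \otimes M$. It permutes the four tensor factors of $M$ in cycles. In a cycle of length $r$, the element $\tau^r$ acts on one factor as a rotation, and so fixes a non-zero vector. Transporting these vectors around the cycles and taking their tensor product, we see that $\tau$ has eigenvalue $1$ on $M$. This proves the claim for $\tau \in \Gamma_{K_2}$.

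Any other $\tau$ permutes the factors in a $4$-cycle, and is conjugate to the product of this cycle with an element $(u,1,1,1)$. Let $e_0,e_+,e_-$ be a complex eigenbasis for $u$, with eigenvalues $1,\zeta,\zeta^{-1}$. The vector $e_+ \otimes e_- \otimes e_0 \otimes e_0$ is fixed by $\tau^4$, and its four translates are linearly independent. So $t^4-1$ divides the characteristic polynomial of $\tau$ on $M$. On $E[\ell]$ the eigenvalues of $\tau$ are $\pm\sqrt y$ for some $y \in \bF_\ell^\times$. Hence both $\sqrt y$ and $\sqrt{-y}$ are eigenvalues on the tensor product. One of them is in $\bF_\ell$, since $\ell \equiv 3 \pmod 4$. This proves the claim.

Now let $\sigma \in \Gamma_K$. It permutes the $h$ summands of the induced module, and has a cycle of odd length $r \le h$. By the claim, $\sigma^r$ has an eigenvalue $y \in \bF_\ell^\times$ on a summand in this cycle. All $r$th roots of $y$ are then eigenvalues of $\sigma$, and one of them is in $\bF_\ell$ because $r$ is prime to $\ell-1$. So $A$ has an $\ell$-isogeny locally.

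It remains to prove that $A[\ell]$ is irreducible. Its restriction to $\Gamma_{K'}$ is the sum of $2h$ conjugates of $\chi \otimes M$, indexed by $\Gal(K_2/K)$. These are absolutely irreducible and are permuted transitively by $\Gamma_K$, so it suffices to show that they are pairwise non-isomorphic. The commutator subgroup of $\Gamma_{K'}$ acts on them through $A_4^{4h}$. On each conjugate, exactly four factors $A_4$ act non-trivially, and these determine its index modulo $\Gal(K_2/K_1)$. So we need only distinguish $\chi \otimes M$ from $\chi' \otimes M$. At a place above $\ell$, the module $M$ is unramified and $E$ has good ordinary reduction. Thus one of these two representations is unramified there and the other is not.
\end{proof}

\subsection{Proof of the main theorem}

Proposition~\ref{prop:real} shows that (a) implies both (b) and (d). Each of (b) and (d) implies (c). Finally, (c) implies (a) by Proposition~\ref{prop:imag}. \qed

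\subsection{Further results} \label{ss:further}

We now let $K$ be any number field. The following observation will be used twice.

\begin{lemma} \label{lem:rational}
Let $\chi_1,\ldots,\chi_r$, with $r \le n$, be continuous characters $\Gamma \to \bF_{\ell^N}^\times$, where $\Gamma \subset \Gamma_K$ is a closed subgroup containing the inertia groups above $\ell$. Suppose that $\ell$ is unramified in $K$ and large in terms of $n$, and that the tame weights of the $\chi_i$ are $0$ or $1$. If at each element of $\Gamma$ some $\chi_i$ takes a value in $\bF_\ell$, then some $\chi_i^{\ell-1}$ has order at most $n$ and is unramified above $\ell$.
\end{lemma}

\begin{proof}
The kernels of the $\chi_i^{\ell-1}$ cover $\Gamma$, so one of them has index at most $n$. On an inertia group above $\ell$, this character has the form $(\phi\lambda-\lambda) \circ \theta_N$ with $\lambda \in \{0,1\}^N$. By Lemma~\ref{lem:torus}, $\phi\lambda=\lambda$.
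\end{proof}

\begin{proposition} \label{prop:end}
Suppose that all endomorphisms of $A_{\ol K}$ are defined over $K$, or that $A_{\ol K}$ has no non-zero factor of CM type. Then $(A,\ell)$ is a counterexample for only finitely many $\ell$.
\end{proposition}

\begin{proof}
Let $\ell$ be large in terms of $A$, and suppose that $A$ has an $\ell$-isogeny locally. By a theorem of Serre, there is a finite extension $K_0/K$ over which all the $\ell$-adic monodromy groups of $A$ are connected. Let $\mathcal G/\bZ_\ell$ be the Zariski closure of the image of $\Gamma_{K_0}$ on the Tate module. By Wintenberger's theorem (\cite{wintenberger}; see also \cite[Theorem 1.2]{zywina}), $\mathcal G$ is reductive, and the image contains the commutator subgroup of $\mathcal G(\bZ_\ell)$. So the mod $\ell$ image contains the perfect group $H(\bF_\ell)^+$, where $H$ is now the derived group of $\mathcal G_{\bF_\ell}$.

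By Pink's theorem \cite[Corollary 5.11]{pink}, the highest weights of the derived group on the rational Tate module are minuscule or zero on each simple factor. The weights are the same on the two fibers of $\mathcal G$. Hence the weights of $H$ have norm at most $1$, and its zero weight space $V_0$ is the reduction of the lattice of invariants of the derived group. In particular, $H$ acts trivially on $V_0$, and $\Gamma_{K_0}$ acts on it by a sum of characters $\chi_i$.

Let $\sigma$ be in the mod $\ell$ image of $\Gamma_{K_0}$. We have $\sigma H=zH$ with $z$ central in $\mathcal G(k)$. Proposition~\ref{prop:coset} gives $a \in \bF_\ell^\times$ that is an eigenvalue of $zt$ for every $t$ in a maximal torus of $H$. It must occur on $V_0$, so $a=\chi_i(\sigma)$ for some $i$. In particular $V_0 \ne 0$.

It follows that, for some simple factor $B$ of $A_{\ol K}$, the module $V_\ell(B) \otimes \ol\bQ_\ell$ has a one-dimensional constituent. By Faltings' theorem, all its constituents have dimension $2\dim(B)/r$, where $r$ is the degree of a maximal subfield of $\End(B) \otimes \bQ$. So $B$ is of CM type. This settles the second case.

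In the first case, let $L$ be the compositum of all extensions of $K_0$ of degree at most $2g$ that are unramified at the good finite places of $A$. It is a number field independent of $\ell$. By Lemma~\ref{lem:rational}, some $\chi_i$ is $\bF_\ell^\times$-valued on $\Gamma_L$. So $A[\ell]$ contains a $\Gamma_L$-stable line. For large $\ell$, the module $A[\ell]$ is semi-simple under both $\Gamma_K$ and $\Gamma_L$, with commutant $\End(A) \otimes \bF_\ell$ in both cases \cite{mw}. The two groups thus span the same algebra, and the line is $\Gamma_K$-stable.
\end{proof}

Finally, we find the least dimension in which infinitely many strong counterexamples can occur. The lower bound is close in spirit to the results of \cite{lv}.

\begin{proposition} \label{prop:surface}
Suppose that $g \le 2$, that $\ell$ is unramified in $K$ and larger than an absolute constant, and that $A$ is semistable at the places above $\ell$. Then $(A,\ell)$ is not a strong counterexample.
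\end{proposition}

\begin{proof}
Suppose that it is, and apply Proposition~\ref{prop:envelope} to the image $G$. A polarization of minimal degree is not divisible by $\ell$, so by irreducibility it gives a non-degenerate alternating form on $A[\ell]$, with multiplier $\omega$. By Proposition~\ref{prop:coset} with $\sigma=1$, zero is a weight of $H$. The irreducible $H$-summands of $A[\ell] \otimes k$ all have the same dimension, which divides $4$. An irreducible representation of a semi-simple group of dimension $2$ or $4$ has no zero weight. So $H$ is trivial.

By \eqref{eq:inertia}, the normal subgroup $G'$ of $G$ generated by the inertia groups above $\ell$ lies in $Z$. By Lemma~\ref{lem:rational}, one of its characters is $\bF_\ell^\times$-valued. Hence $A[\ell]$ is a sum of eigenspaces for $G'$, permuted transitively by $G$. The alternating form pairs the eigenspace of $\chi$ with that of $\chi^*=\omega\chi^{-1}$, and $\chi^* \ne \chi$ because the tame weights are $0$ or $1$. So there are two or four eigenspaces. In either case some $\sigma \in G$ induces the permutation $\chi \mapsto \chi^*$: the centralizer in $S_4$ of a double transposition is dihedral of order $8$, and each of its transitive subgroups contains the center.

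If the eigenspaces are lines, then $\sigma^2=-\omega(\sigma)$. If they are planes, then $\sigma^2$ has the same eigenvalues on both, with product $\det\sigma=\omega(\sigma)^2$. In both cases, those eigenvalues of $\sigma^2$ that lie in $\bF_\ell$ belong to a single square class. Choose $\tau \in G'$ with $\omega(\tau)$ a non-square. Then $(\sigma\tau)^2=\omega(\tau)\sigma^2$, so one of $\sigma$ and $\sigma\tau$ has no eigenvalue in $\bF_\ell$. This is a contradiction.
\end{proof}

\begin{proposition} \label{prop:threefold}
There is an abelian threefold $A$ over $K=\bQ(i)$ such that $(A,\ell)$ is a strong counterexample for all large primes $\ell \equiv 13 \pmod{24}$.
\end{proposition}

\begin{proof}
We use a semi-linear group related to the Hessian group; twists of this kind also occur in \cite{fks}. Let $\zeta$ be a primitive cube root of unity, and put $F=\bQ(\zeta)$. On $F^3$, with basis $e_r$ for $r \in \bZ/3\bZ$, define
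\[
Xe_r=e_{r+1}, \qquad Ye_r=\zeta^re_r, \qquad De_r=\zeta^{r^2}e_r, \qquad \Phi e_r=\frac{1}{\sqrt{-3}}\sum_s\zeta^{rs}e_s.
\]
The group $P=\langle X,Y\rangle$ has order $27$ and exponent $3$, and acts absolutely irreducibly. Put $J=D\Phi\iota$, where $\iota$ is complex conjugation of coordinates. Then $JXJ^{-1}=Y$ and $JYJ^{-1}=\zeta XY^2$. So $J$ inverts the center of $P$, and acts on the quotient $\bF_3^2$ with characteristic polynomial $t^2-2t-1$, whose roots have order $8$.

The matrix $J^2=D\Phi D^{-1}\Phi^{-1}$ is unitary, with determinant $1$ and trace $\vert\tr D\vert^2/3=1$. Its eigenvalues are therefore $1,i,-i$. Thus $J$ has order $8$, and we put $\Delta=P \rtimes \langle J\rangle$. The linear elements of $\Delta$ have order dividing $12$. For odd $r$, the element $J^r$ has trivial centralizer in $P$, so every element of $PJ^r$ is $P$-conjugate to $J^r$. Hence the square of every non-linear element of $\Delta$ has eigenvalues $1,i,-i$.

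The extension $KF/K$ lies in a cyclic extension of degree $8$. Indeed, the obstruction lies in $\mathrm{H}^2(K,\bZ/4\bZ) \cong \mathrm{Br}(K)[4]$, so it can be checked locally. It vanishes away from $3$, where $KF/K$ is unramified. It vanishes at $3$ because the completion contains the eighth roots of unity. Split embedding problems with nilpotent kernel over a number field have proper solutions, by Shafarevich's theorem \cite[\S IX.6]{nsw}. So there is a surjection $\Gamma_K \to \Delta$ under which $\Gamma_{KF}$ is the preimage of the linear elements.

Let $\Lambda \cong \cO_F^3$ be a $\Delta$-stable $\cO_F$-lattice, and let $E$ be the curve $y^2=x^3+1$. The semi-linear action of $\Gamma_K$ on $\Lambda$ is a cocycle with values in $\GL_3(\cO_F)=\mathrm{Aut}(E^3_{\ol K})$. It defines a twist $A$ of $E^3$ with $A[\ell]=\Lambda \otimes_{\cO_F} E[\ell]$.

Let $\ell \equiv 13 \pmod{24}$ be large. Then $\ell$ splits in $F$, so $A[\ell]=U \oplus U'$ under $\Gamma_{KF}$, each summand being a reduction of $\Lambda$ twisted by an $\bF_\ell^\times$-valued character. The summands are absolutely irreducible, and they are distinguished by inertia above $\ell$, as in Proposition~\ref{prop:imag}. The elements outside $\Gamma_{KF}$ exchange them, so $A[\ell]$ is irreducible. Since $\ell \equiv 1 \pmod{12}$, elements of $\Gamma_{KF}$ have all their eigenvalues in $\bF_\ell$. For any other $\sigma$, the eigenvalues of $\sigma^2$ on $U$ are $y,iy,-iy$ for some $y \in \bF_\ell^\times$. Since $\ell \equiv 5 \pmod 8$, the element $i \in \bF_\ell$ is a non-square, so one of these is a square. Thus $\sigma$ has an eigenvalue in $\bF_\ell$.
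\end{proof}

\end{document}
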